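\documentclass[a4paper, 11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmq}{Remark}[section]

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\newcommand{\E}{\mathbb{E}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Lipschitz transport onto free log-concave laws}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Free log-concave laws are the large $N$ limits of unitarily invariant log-concave random matrices. We prove that each of them is the image of a semicircular system under a Lipschitz map whose constant is controlled by the covariance matrix alone. Neither uniform convexity nor regularity is assumed, the number of variables plays no role, and the classical version of the statement is false. Along the free CLT the Lipschitz constant tends to one at the optimal rate $k^{-1/2}$, again uniformly in the number of variables. Dimension-free logarithmic Sobolev inequalities, Sobolev inequalities and eigenvalue bounds follow.
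\end{abstract}

MSC: 46L54; 60F05; 60B20.

\section{Introduction}

Throughout, $M$ is a von Neumann algebra with a faithful normal tracial state $\varphi$, and $\mathcal P=\mathbb C\langle t_1,\dots,t_n\rangle$. Tuples $X=(x_1,\dots,x_n)\in M^n$ are self-adjoint. We write $\Cov(X)$ for the covariance matrix of $X$, and call $X$ isotropic if it is centered and $\Cov(X)=I_n$. The letter $S$ denotes a standard semicircular $n$-tuple. We study the following class of laws.

\begin{defn}
A tuple $X$ is log-concave if, for infinitely many $N$, there is a random $n$-tuple $X^N$ of Hermitian $N\times N$ matrices, with a log-concave law invariant under simultaneous unitary conjugation, such that $\tr P(X^N)\to\varphi(P(X))$ in probability for all $P\in\mathcal P$. Here $\tr=N^{-1}\Tr$.
\end{defn}

The class contains the free Gibbs states that arise from convex matrix models. It also contains the limits of uniform measures on invariant convex bodies, and laws with infinite free Fisher information, such as the arcsine law and the free Poisson law of rate one.

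C\'ebron, Fathi and Mai \cite{CFM} showed that the free Stein discrepancy of \cite{FN17}, and with it the speed of the free CLT, is controlled by the best constant $C_{opt}(X)$ in the free Poincar\'e inequality
$$\|P(X)-\varphi(P(X))\|_2^2\le C_{opt}(X)\,\|\partial P(X)\|_2^2 .$$
The general bound on this constant grows linearly with $n$. Diez \cite{Die26} recently proved that $C_{opt}(X)\le C\|\Cov(X)\|$ for tuples with Lipschitz conjugate variables and nonnegative curvature, a free form of the Kannan--Lov\'asz--Simonovits (KLS) bound. A Poincar\'e inequality concerns a single eigenvalue. We ask for a much stronger comparison with the semicircular law.

\begin{defn}
A tuple $X$ is an $L$-Lipschitz image of $S$ if it has the law of a self-adjoint tuple $T\in W^*(S)^n$ which lies in the domain of the closed Jacobian $\J$ and satisfies $\|\J T\|\le L$ in $M_n(W^*(S)\bar\otimes W^*(S)^{op})$.
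\end{defn}

The operators $\partial$ and $\J$ are recalled in Section 2. For $n=1$, the definition says that $T$ is an $L$-Lipschitz function on $[-2,2]$. Our main result is the following.

\begin{thm}\label{thm:main}
There is a universal constant $C$ such that, for every $n$, every log-concave $n$-tuple $X$ is a $C\|\Cov(X)\|^{1/2}$-Lipschitz image of $S$.
\end{thm}

The bound is optimal up to the value of $C$, since an $L$-Lipschitz image has $\|\Cov(X)\|\le L^2$. It has no classical counterpart. Caffarelli's contraction theorem \cite{Caf00} requires a uniformly convex potential, and the exponential distribution is not a Lipschitz image of the Gaussian at all. In free probability, transport maps were built for nearly quadratic potentials in \cite{GS14}, and for classes of uniformly convex potentials in \cite{DGS,Jek}, with estimates that depend on the modulus of convexity.

Theorem \ref{thm:main} comes from the case $k=1$ of a dimension-free central limit theorem.

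\begin{thm}\label{thm:clt}
Let $X^{(1)},X^{(2)},\dots$ be free copies of an isotropic log-concave $n$-tuple, and let $Y^k=k^{-1/2}(X^{(1)}+\dots+X^{(k)})$. For every $k\ge1$, the tuple $Y^k$ is a $(1+C/\sqrt k)$-Lipschitz image of $S$, where $C$ is universal.
\end{thm}

The rate cannot be improved. For the centered free Poisson law of rate one, the spectrum of $Y^k$ reaches $2+k^{-1/2}$, while a centered $L$-Lipschitz function of a standard semicircular variable is at most $2L$. The classical statement fails for every $k$, as the gamma distributions show.

Lipschitz maps transfer the functional inequalities of the semicircular law.

\begin{cor}\label{cor}
Let $X$ be an $L$-Lipschitz image of $S$, for instance a log-concave tuple with $L=C\|\Cov(X)\|^{1/2}$. Let $P\in\mathcal P$ and $f=P(X)$.
\begin{enumerate}
\item $\varphi(|f|^2\log|f|^2)-\|f\|_2^2\log\|f\|_2^2\le 2L^2\|\partial P(X)\|_2^2$.
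\item $\|f-\varphi(f)\|_3\le C'L\|\partial P(X)\|_2$, with $C'$ universal.
\item The min-max values of $\|\partial P(X)\|_2^2/\|P(X)\|_2^2$ satisfy $\lambda_j(X)\ge L^{-2}\lambda_j(S)$ for all $j$. Here $(\lambda_j(S))$ lists each integer $d\ge0$ with multiplicity $n^d$.
\item If $X$ is centered, it has a free Stein kernel relative to $\frac12\sum t_i^2$ of operator norm at most $L^2$.
\end{enumerate}
\end{cor}

Under strictly positive curvature, Diez \cite{Die26} proved that the free Laplacian has discrete spectrum. He also raised the question of a comparison with the semicircular eigenvalues in the manner of E.~Milman \cite{Mil18}, and settled it for $n=1$. Item 3 gives such a comparison for log-concave tuples and all $n$, up to a universal factor, with the covariance in place of the curvature. A modified logarithmic Sobolev inequality under curvature assumptions was obtained in \cite{CGP}. The hypotheses of \cite{Die26} do not refer to matrix models, and we do not know whether they imply log-concavity in our sense.

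Our map is a limit of the heat flow maps of Kim and Milman \cite{KM12}; we do not claim that it is the optimal transport map. As in \cite{MS22}, its Lipschitz constant is governed by the conditional covariance of a signal given a noisy observation, which is the covariance process of Eldan's stochastic localization \cite{Eld13}. Convexity controls this covariance when the noise is small. When the noise is large, we construct from the free cumulants of $X$ a \emph{Lipschitz function of the noise} that has the same conditional expectation as the signal. This is done in Sections 2 and 3 by iterating the Poincar\'e inequality. Similar iterations appear in Fathi's higher-order Stein kernels \cite{Fat21} and in the proof of the KLS theorem \cite{BKL}. Classically the resulting series has factorial growth, whereas here it converges. Section 4 passes from matrices to their limits, and Section 5 combines these steps with the classical KLS theorem.

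\section{Cumulants and the Poincar\'e constant}

We first fix notation. The derivations $\partial_j:\mathcal P\to\mathcal P\otimes\mathcal P$ are determined by $\partial_jt_i=\delta_{ij}1\otimes1$. We write $\partial P$ for the row $(\partial_1P,\dots,\partial_nP)$, and $\J P=(\partial_jP_i)_{i,j}$ for a tuple $P$. Tensors are multiplied by the rule $(a\otimes b)(c\otimes d)=ac\otimes db$. The square of the norm $\|\cdot\|_2$ of a tuple or of a matrix is the sum of the squared $L^2$ norms of its entries.

For a word $I=i_1\cdots i_d$ in the letters $1,\dots,n$, let $|I|=d$ and let $\bar I$ be the reversed word. The Wick polynomials $W_I$ form an orthonormal basis of $L^2(W^*(S))$, with $W_\emptyset=1$, $W_I^*=W_{\bar I}$ and
\begin{equation}\label{eq:wick}
\partial_jW_I=\sum_{I=I'jI''}W_{I'}\otimes W_{I''}.
\end{equation}
The closure of $\partial$ has domain $H^1(S)=\{\sum\hat f(I)W_I:\sum|I||\hat f(I)|^2<\infty\}$. The bounded elements of $H^1(S)$ form an algebra on which the Leibniz rule holds \cite{DL92}. For a tuple $T$ of such elements we therefore have
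\begin{equation}\label{eq:chain}
\partial(P(T))=(\partial P)(T)\,\J T .
\end{equation}
Voiculescu's identity $f\otimes1-1\otimes f=\sum_j\partial_jf\,(s_j\otimes1-1\otimes s_j)$, which is also the basis of \cite{CFM}, extends to $H^1(S)$ by continuity. Applying $\mathrm{id}\otimes\varphi$ gives
\begin{equation}\label{eq:bounded}
\|f-\varphi(f)\|\le4\sum_j\|\partial_jf\| .
\end{equation}
In particular, a tuple with a bounded Jacobian is bounded.

Let $\kappa(I)$ be the free cumulant $\kappa(x_{i_1},\dots,x_{i_d})$ of a tuple $X$. Since $\varphi$ is a trace, $\kappa(I)$ is invariant under cyclic permutations of $I$.

\begin{prop}\label{prop:cum}
Assume that $C_{opt}(X)\le\rho^2$, and set $R=8\rho$. For all $p,q\ge1$, the $n^p\times n^q$ matrix $K_{p,q}=(\kappa(IJ))_{|I|=p,|J|=q}$ has operator norm at most $R^{p+q}$. In particular, $\|x_i\|\le4R$ if $X$ is centered.
\end{prop}

\begin{proof}
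For a monomial $P$, let
$$c^X_I(P)=\sum_{P=P_0t_{i_1}P_1\cdots t_{i_d}P_d}\ \prod_{l=0}^d\varphi(P_l(X)),$$
and extend $c_I^X$ linearly. These forms are unitriangular with respect to the monomials, so $\mathcal P$ has a unique basis $(U_I^X)$ with $c^X_J(U^X_I)=\delta_{IJ}$, and $\deg U_I^X=|I|$. These are the free Appell polynomials of Anshelevich \cite{Ans04}. They have mean zero for $I\ne\emptyset$. They obey the rule \eqref{eq:wick}, because $(c^X_{I'}\otimes c^X_{I''})\partial_j=c^X_{I'jI''}$. For the same reason, $U_I^S=W_I$.

Let $b_d$ be the norm of the map $a\mapsto\sum_{|I|=d}a_IU^X_I(X)$ from $\ell^2$ to $L^2$. We apply the Poincar\'e inequality and split \eqref{eq:wick} according to $|I'|$. This gives $b_0=1$ and $b_d\le\rho\sum_{l+m=d-1}b_lb_m$. By the Catalan recursion, $b_d\le(4\rho)^d$. Hence the matrix $\Gamma_{p,q}=(\varphi(U^X_I(X)U^X_J(X)))_{|I|=p,|J|=q}$ has norm at most $(4\rho)^{p+q}$.

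For any two tuples $X$ and $Z$, the moment-cumulant formula gives
\begin{equation}\label{eq:through}
\varphi(P(X)Q(Z))=\sum_{I,J}c^X_I(P)\,c_J^Z(Q)\,\gamma(I,J).
\end{equation}
Here $\gamma(I,J)$ is the sum of the products of cumulants over the noncrossing partitions of $(x_{i_1},\dots,x_{i_p},z_{j_1},\dots,z_{j_q})$ in which every block meets both words, and $\gamma(\emptyset,\emptyset)=1$. Indeed, for monomials $P$ and $Q$, fix the blocks that meet both. Every other block lies within one of the gaps that they leave in $P$ or in $Q$, and each gap contributes its moment.

With $Z=X$, we find that $\Gamma_{p,q}=(\gamma(I,J))$. The outermost block of a partition counted by $\gamma(I,J)$ consists of an initial segment of $I$ and a final segment of $J$. Either it is the only block, or it leaves a nonempty part of each word. Up to a permutation of the columns in each term, we thus have
$$\Gamma_{p,q}=K_{p,q}+\sum_{0<p'<p}\ \sum_{0<q'<q}K_{p',q'}\otimes\Gamma_{p-p',q-q'}.$$
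Since $1+(2^{p-1}-1)(2^{q-1}-1)\le2^{p+q-2}$, induction gives $\|K_{p,q}\|\le2^{p+q-2}(4\rho)^{p+q}$. The last assertion holds because $d$ points have at most $4^d$ noncrossing partitions.
\end{proof}

We now evaluate the $R$-transform of $X$ on $S$, in Wick order.

\begin{prop}\label{prop:r}
Let $X$ be centered with $C_{opt}(X)\le\rho^2$, let $R=8\rho$ and let $0<v\le1/(2R)$. Define the self-adjoint tuple $r=\sum_{d\ge1}r^{(d)}$ by
$$r^{(d)}_i=v^d\sum_{|I|=d}\kappa(i\bar I)\,W_I .$$
Then $\J r^{(1)}=v\Cov(X)$ and $\sum_{d\ge2}\|\J r^{(d)}\|\le30R^3v^2$. Moreover, if $S$ is free from $X$ and $Z=S+vX$, then
\begin{equation}\label{eq:trade}
\varphi(x_iP(Z))=\varphi(r_iP(Z))\qquad\text{for all }P\in\mathcal P .
\end{equation}
\end{prop}

\begin{proof}
The series converges in $L^2$, since $\|r_i^{(d)}\|_2\le v^dR^{d+1}$. By \eqref{eq:wick},
$$\partial_jr_i^{(d)}=v^d\sum_{|I|+|J|=d-1}\kappa(i\bar Jj\bar I)\,W_I\otimes W_J .$$
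We estimate this matrix as in the operator-valued Haagerup inequality \cite{Buc99}. It acts on $\mathbb C^n\otimes L^2\otimes L^2$, with $W_I$ multiplying the first copy of $L^2$ on the left and $W_J$ multiplying the second on the right. Left multiplication by $W_I$ is the sum, over the splittings $I=I_1I_2$, of the partial isometries $W_{\bar I_2w}\mapsto W_{I_1w}$. Right multiplication by $W_J$ is the sum, over $J=J_1J_2$, of the partial isometries $W_{w\bar J_1}\mapsto W_{wJ_2}$.

Fix the four lengths $|I_1|,|I_2|,|J_1|,|J_2|$. The corresponding part of $\J r^{(d)}$ is an amplification of the scalar matrix with row index $(I_1,i,J_2)$, column index $(J_1,j,I_2)$, and entries
$$v^d\kappa(i\bar J_2\bar J_1j\bar I_2\bar I_1)=v^d\kappa(\bar I_1i\bar J_2\ \bar J_1j\bar I_2).$$
By Proposition \ref{prop:cum}, its norm is at most $v^dR^{d+1}$. There are $\binom{d+2}{3}$ choices of lengths, and $\sum_{d\ge2}\binom{d+2}{3}2^{2-d}=30$. This proves the bound.

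For \eqref{eq:trade}, we apply \eqref{eq:through} to the pairs $(X,Z)$ and $(S,Z)$. By freeness,
\begin{equation}\label{eq:coef}
\varphi(x_iP(Z))=\sum_{J\ne\emptyset}v^{|J|}\kappa(iJ)\,c_J^Z(P),\qquad\varphi(W_J^*P(Z))=c_J^Z(P).
\end{equation}
Substituting the second formula into the first gives \eqref{eq:trade}.
\end{proof}

\section{Trading the signal for the noise}

We shall need \eqref{eq:trade} for limits of arbitrary functions of a matrix model of $Z$. Such a limit need not obviously belong to $W^*(Z)$, but it does satisfy the same first-order equation as $P(Z)$. We show in this section that the equation is enough.

Let $S'$ be a second standard semicircular $n$-tuple, free from $S$. Derivatives with respect to $S'$ are written $\partial'$ and $\J'$, while $\partial$ and $\J$ refer to $S$.

\begin{defn}
Let $X\in H^1(S')^n$ be centered and self-adjoint, with a bounded Jacobian $\Lambda=\J'X$. We say that $X$ satisfies the extended Poincar\'e inequality with constant $\rho^2$ if
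$$\|\psi-\varphi(\psi)\|_2\le\rho\|\eta\|_2$$
whenever $\psi\in H^1(S')$, $\eta\in L^2(W^*(S')\bar\otimes W^*(S')^{op})^n$ and $\partial'\psi=\eta\Lambda$.
\end{defn}

By \eqref{eq:chain}, this implies $C_{opt}(X)\le\rho^2$.

\begin{prop}\label{prop:trade}
Assume that $X$ satisfies the extended Poincar\'e inequality with constant $\rho^2$, and let $v$ and $r$ be as in Proposition \ref{prop:r}. If $f\in H^1(S',S)$ satisfies
\begin{equation}\label{eq:pde}
\partial'f=v\,(\partial f)\,\Lambda,
\end{equation}
then $\varphi(x_if)=\varphi(r_if)$ for all $i$.
\end{prop}

\begin{proof}
The Wick basis of $(S',S)$ is indexed by words in primed and unprimed letters. A word with $d$ unprimed letters has $d+1$ gaps around them, each filled by a possibly empty primed word.

Fix $D\ge1$ and let $Z=S+vX$. Set $P=\sum\hat f(I)U_I^Z$, where $I$ runs over the unprimed words of length less than $D$, and let $g=f-P(Z)$. By \eqref{eq:chain}, $g$ also satisfies \eqref{eq:pde}. By \eqref{eq:coef}, $\hat g$ vanishes on the unprimed words of length less than $D$. Since $\deg P<D$, we have $\hat g=\hat f$ on all words with at least $D$ unprimed letters.

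Let $\alpha$ be a word that is empty or ends with an unprimed letter, and let $\beta$ be a word that is empty or starts with one. With $a$ and $b$ running over primed words, put
$$\psi=\sum_a\hat g(\alpha a\beta)W_a,\qquad\eta_j=\sum_{a,b}\hat g(\alpha ajb\beta)\,W_a\otimes W_b .$$
Consider the map that sends $W_{\alpha a}\otimes W_{b\beta}$ to $W_a\otimes W_b$ and the other basis vectors to zero. It commutes with right multiplication by $W^*(S')\bar\otimes W^*(S')^{op}$, because $W_{\alpha a}=W_\alpha W_a$ and $W_{b\beta}=W_bW_\beta$. Applying it to \eqref{eq:pde} gives $\partial'\psi=v\eta\Lambda$. Hence
\begin{equation}\label{eq:gap}
\|\psi-\varphi(\psi)\|_2^2\le\theta\|\eta\|_2^2,\qquad\theta=\rho^2v^2 .
\end{equation}

For $0\le m\le d+1$, let $\omega(d,m)$ be the sum of $|\hat g|^2$ over the words with $d$ unprimed letters whose first $m$ gaps are empty. For $m\le d$, we sum \eqref{eq:gap} over the unprimed words $\alpha$ of length $m$ and the words $\beta$ with $d-m$ unprimed letters. We obtain
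$$\omega(d,m)-\omega(d,m+1)\le\theta\,\omega(d+1,m).$$
If $d<D$, then $\omega(d,d+1)=0$, and so $\omega(d,m)\le\theta\sum_{l=m}^d\omega(d+1,l)$. The numbers $\Omega_d=\max_{m\le d}2^m\omega(d,m)$ therefore satisfy $\Omega_d\le2\theta\,\Omega_{d+1}$ for $d<D$, and
$$\omega(0,0)\le(2\theta)^D\Omega_D\le(4\theta)^D\|f\|_2^2 .$$
Now $\omega(0,0)$ is the squared norm of the projection of $g$ onto $L^2(W^*(S'))$, a space that contains $x_i$. Using \eqref{eq:trade}, we get
$$|\varphi((x_i-r_i)f)|=|\varphi((x_i-r_i)g)|\le\Big((2\rho v)^D\|x_i\|_2+\sum_{d\ge D}\|r_i^{(d)}\|_2\Big)\|f\|_2 .$$
Since $2\rho v\le1/8$, the right-hand side tends to zero as $D\to\infty$.
\end{proof}

\section{Matrix limits and the heat flow}

Let $E_N^m$ be the space of $m$-tuples of Hermitian $N\times N$ matrices, with the norm $|x|^2=N\sum\Tr(x_i^*x_i)$. Its standard Gaussian vector $G$ is a tuple of independent GUE matrices. For a random vector $\xi$ and a random operator or tensor $B$, set
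$$\|\xi\|_N^2=N^{-2}\E|\xi|^2,\qquad\|B\|_N^2=N^{-2}\E\|B\|_{HS}^2,$$
and let $\langle\cdot,\cdot\rangle_N$ be the associated inner products. For a sequence $B_N$ of random operators between such spaces, let $[B_N]$ be the smallest $L$ for which one can write
$$B_N=B_N'+B_N'',\qquad\|B_N'\|\le L,\qquad\|B_N''\|_N\to0 .$$
The minimum is attained by truncating the singular values.

We identify real operators with their complexifications, and let $a\otimes b$ act on matrices by $y\mapsto ayb$. A matrix $Q$ of polynomial tensors then defines a random operator $Q(G)$, and the differential of a polynomial map is $DP(G)=\J P(G)$. By Voiculescu's theorem \cite{Voi91}, $\|P(G)\|_N\to\|P(S)\|_2$, and the singular value distribution of $Q(G)$ converges in moments to that of $Q(S)$. In particular, $[Q(G)]=\|Q(S)\|$. In this section $S$ has $m$ components.

\begin{lem}\label{lem:limit}
Let $F_N:E_N^m\to E_N^n$ be smooth maps that commute with unitary conjugation, such that $|F_N(G)|/N$ and $\|DF_N(G)\|$ are bounded in $L^4$. There is a self-adjoint $F\in H^1(S)^n$ such that, along a subsequence, the following hold for all polynomial $P$ and $Q$.
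\begin{itemize}
\item[(a)] $\|F_N-P\|_N\to\|F-P\|_2$.
\item[(b)] $\langle DF_N,Q\rangle_N\to\langle\J F,Q\rangle$, and $\|\J F\|\le[DF_N]$.
\item[(c)] If $\|D^2F_N\|_N$ is bounded, then $\|DF_N-Q\|_N\to\|\J F-Q\|_2$.
\end{itemize}
\end{lem}

\begin{proof}
We first treat each component of $F_N$ separately. By the Gaussian Poincar\'e inequality, $\tr(W_I(G)^*F_N(G))$ has variance $O(N^{-2})$. Along a subsequence it thus converges in $L^2$ to a constant $a_I$, for every $I$. Let $F^{\le d}=\sum_{|I|\le d}a_IW_I$, and let $\Pi_d$ be the orthogonal projection onto the polynomials of degree at most $d$ in the entries of $G$.

The map $F_N'=\Pi_dF_N-F^{\le d}$ is an equivariant polynomial map of degree at most $d$. By the first fundamental theorem for matrix invariants \cite{Pro76}, it is a trace polynomial. Hence $F_N'=\sum_{|I|\le d}\lambda_I(G)W_I(G)$, where the $\lambda_I$ are scalar polynomials of degree at most $d$, depending on $N$. The Gram matrix of the $W_I(G)$ for $\tr$ tends to the identity in probability, and $\|F_N'\|_N$ is bounded. So the $\lambda_I(G)$ are bounded in probability. As Gaussian polynomials of bounded degree, they are then bounded in $L^2$. It follows that
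$$\|F_N'\|_N^2=\langle F_N-F^{\le d},F_N'\rangle_N=\sum_{|I|\le d}\E\Big[\bar\lambda_I\,\tr\big(W_I^*(F_N-F^{\le d})\big)\Big]\longrightarrow0,$$
and also $\|DF_N'\|_N\le\sqrt d\,\|F_N'\|_N\to0$.

Therefore $\|\partial F^{\le d}\|_2\le\sup_N\|DF_N\|_N<\infty$, and $F=\sum a_IW_I$ belongs to $H^1(S)$. Part (a) follows from $\|F_N-\Pi_dF_N\|_N\le d^{-1/2}\|DF_N\|_N$. Since $D\Pi_d=\Pi_{d-1}D$, we obtain the convergence in (b), and the same tail estimate applied to $DF_N$ gives (c). Finally,
$$|\langle\J F,Q\rangle|\le[DF_N]\,\lim N^{-2}\E\Tr|Q(G)|=[DF_N]\,\|Q(S)\|_1,$$
and the norm bound in (b) follows by duality.
\end{proof}

\begin{rmq}\label{rmq}
Two consequences will be used below. First, $\arctan$ is bounded and $1$-Lipschitz for $L^2$ norms, so (a) gives $\E\tr P(\arctan F_N)\to\varphi(P(\arctan F))$, with $\arctan$ applied to each component. The law of $F$ is thus determined by the laws of the $F_N(G)$. Second, the conclusion of (c) persists when $DF_N$ or its adjoint is multiplied by a fixed $Q(G)$. Indeed, the operator norm of a GUE matrix is bounded in every $L^p$, and is at most $3$ with probability tending to one.
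\end{rmq}

We next recall the flow of \cite{KM12}, in a convenient time scale. A density $e^{-V}$ is $\eps$-uniformly log-concave if $V-\eps|\cdot|^2/2$ is convex. It then satisfies a Poincar\'e inequality with constant $1/\eps$ \cite{BL76}.

\begin{lem}\label{lem:flow}
Let $Y$ be an $\eps$-uniformly log-concave vector in a Euclidean space, let $G$ be an independent standard Gaussian, and let $Z_u=G+uY$ for $u\ge0$. Denote by $m_u(z)$ and $A_u(z)$ the mean and the covariance of $Y$ given $Z_u=z$. Then
\begin{equation}\label{eq:A}
Dm_u=uA_u,\qquad0\le A_u\le\frac1{\eps+u^2},\qquad\|A_u(z)-A_u(z')\|_{HS}\le\frac2\eps|z-z'| .
\end{equation}
The flow $\partial_u\Phi_u=m_u(\Phi_u)$, $\Phi_0=\mathrm{id}$, consists of diffeomorphisms, and $\Phi_u(G)$ has the law of $Z_u$. We have $\|(D\Phi_u)^{-1}\|\le1$. The norm $\|D\Phi_u\|$ and the Lipschitz constant of $D\Phi_u$ for $\|\cdot\|_{HS}$ are bounded in terms of $\eps$ and $u$ only.
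\end{lem}

\begin{proof}
The conditional law of $Y$ has density proportional to $e^{u\langle z,y\rangle-u^2|y|^2/2}$ with respect to the law of $Y$. Its Poincar\'e constant is at most $c=(\eps+u^2)^{-1}$. This gives the first two statements in \eqref{eq:A}. If $\|B\|_{HS}=1$, the conditional variance of $\langle B(Y-m_u),Y-m_u\rangle$ is at most $4c^2$. The derivative of $\langle A_u,B\rangle_{HS}$ in a unit direction $e$ is $u$ times the conditional covariance of this quadratic form with $\langle e,Y\rangle$. It is therefore at most $2uc^{3/2}\le2/\eps$.

The laws of $Z_u$ solve the continuity equation for the Lipschitz field $m_u$, so they are transported by its flow. Finally, $\partial_uD\Phi_u=uA_u(\Phi_u)D\Phi_u$ with $A_u\ge0$. The remaining bounds follow from this equation and its spatial derivative, by Gr\"onwall's lemma.
\end{proof}

If $Y\in E_N^n$ has an invariant law, then $\Phi_u$ commutes with unitary conjugation. Summing over an orthonormal basis of $E_N^n$ shows that $\|D^2\Phi_u\|_N$ is bounded in terms of $n$, $\eps$ and $u$.

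\section{Construction of the transport map}

We use the KLS theorem, in the form given by Bizeul, Klartag and Lehec following work of Song and Zhang \cite[Theorem 1.1]{BKL}. It provides a universal $C_0\ge1$ such that every log-concave probability measure $\mu$ on a Euclidean space satisfies
$$\Var_\mu(f)\le C_0\|\Cov(\mu)\|\int|\nabla f|^2d\mu .$$
From now on $\rho=\sqrt{2C_0}$ and $R=8\rho$, and $X$ is an isotropic log-concave tuple. The first step is to regularize its matrix model.

\begin{lem}\label{lem:reg}
For every small $\eps>0$ there are equivariant maps $\Theta_N:E_N^n\to E_N^n$, defined for infinitely many $N$ and Lipschitz uniformly in $N$, with the following properties.
\begin{enumerate}
\item If $G'$ is standard Gaussian, then $\Theta_N(G')$ is centered and $\frac\eps2$-uniformly log-concave.
\item The maps $\Theta_N$ converge in the sense of Lemma \ref{lem:limit} (a) and (c) to a tuple $X^\eps\in H^1(S')^n$, which satisfies the extended Poincar\'e inequality with constant $\rho^2$.
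\item The moments of $X^\eps$ converge to those of $X$ as $\eps\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
Replace the scalar part $\tr X_i^N$ of each matrix by $g_i/N$, where the $g_i$ are independent standard Gaussians. The resulting law $\mu_0$ is invariant, log-concave and centered, and it has the same limit. By the equivalence of moments for log-concave laws, $\E\tr(x_ix_j)\to\delta_{ij}$ under $\mu_0$.

Let $\mu_t$ be the probability measure proportional to $e^{-t|x|^2/2}\mu_0$. It is centered, and its scalar part is an independent Gaussian of covariance at most one. By Schur's lemma, its covariance on traceless tuples is an $n\times n$ matrix tensored with the identity. The entries of this matrix are $\E_{\mu_t}\tr(x_ix_j)+O(N^{-2})$. Since $\E_{\mu_t}|x|^2$ decreases with $t$, we get $\|\Cov(\mu_t)\|\le2n$ for large $N$. The KLS theorem gives
$$\Big|\frac d{dt}\E_{\mu_t}f\Big|=\frac12\big|\Cov_{\mu_t}(f,|x|^2)\big|\le2nC_0\big(\E_{\mu_t}|\nabla f|^2\ \E_{\mu_t}|x|^2\big)^{1/2}.$$
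For $f=\tr(x_ix_j)$ and for $f=\tr P(\arctan x)$, we have $\E_{\mu_t}|\nabla f|^2=O(N^{-2})$. The means of these functions under $\mu_\eps$ and $\mu_0$ therefore differ by $O(\eps)$, uniformly in $N$.

Apply Lemma \ref{lem:flow} to a vector $\xi$ of law $\mu_\eps$, and set $\Theta_N=\eps\Phi_{1/\eps}$. Then $\Theta_N(G')$ has the law of $\xi+\eps G$, which is $(\eps^{-1}+\eps^2)^{-1}$-uniformly log-concave \cite{BL76}. This proves item 1. For small $\eps$ and large $N$, the covariance of this vector is at most $2$, so its Poincar\'e constant is at most $\rho^2$. Lemma \ref{lem:limit} provides a centered limit $X^\eps$ with a bounded Jacobian $\Lambda$.

Let $P$ be a polynomial and $Q$ a row of polynomial tensors. Applying the Poincar\'e inequality to the coordinates of $P\circ\Theta_N^{-1}$, we get
$$\|P-\E P\|_N\le\rho\|DP\,(D\Theta_N)^{-1}\|_N\le\rho\|Q\|_N+\rho\eps^{-1}\|DP-Q\,D\Theta_N\|_N .$$
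The matrix $\E P(G')$ is scalar, so in the limit
$$\|P-\varphi(P)\|_2\le\rho\|Q\|_2+\rho\eps^{-1}\|\partial'P-Q\Lambda\|_2 .$$
Letting $P\to\psi$ in $H^1$ and $Q\to\eta$ in $L^2$ proves item 2.

By Remark \ref{rmq}, $\varphi(P(\arctan X^\eps))=\varphi(P(\arctan X))+O(\eps)$ for each $P$. Proposition \ref{prop:cum} gives $\|x_i^\eps\|\le4R$, and item 3 follows.
\end{proof}

We now fix $k$, and then fix $\eps$ so small that $\|\Cov(X^\eps)-I_n\|\le30R^3/\sqrt k$. All limits in $N$ are taken along the sequence of Lemma \ref{lem:reg}. The next lemma is the matrix form of Proposition \ref{prop:trade}.

\begin{lem}\label{lem:cond}
Let $0<v\le1/(2R)$, and let $r$ be the tuple associated with $X^\eps$ and $v$ in Proposition \ref{prop:r}. Let $\xi=\Theta_N(G')$, and let $G$ be an independent standard Gaussian. For every self-adjoint $p\in\mathcal P^n$,
$$\limsup_N\big\|\E[\xi-p(G)\mid G+v\xi]\big\|_N\le\|r-p(S)\|_2 .$$
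\end{lem}

\begin{proof}
Write the conditional expectation as $h(G+v\xi)=F_N(G',G)$. Differentiating the conditional density, we find
$$Dh(z)=v\Cov(\xi\mid z)+\Cov(p(G),G\mid z)-\E[Dp(G)\mid z].$$
The conditional law of $G$ is $1$-uniformly log-concave, so $\|Dh(z)\|\le v^{-1}+2\E[\|Dp(G)\|^2\mid z]^{1/2}$. Hence Lemma \ref{lem:limit} applies to $F_N$, with $m=2n$. Let $F\in H^1(S',S)^n$ be a limit along a subsequence that attains the limsup.

The partial differentials of $F_N$ are related by $D_{G'}F_N=v\,D_GF_N\,D\Theta_N$. That is,
$$\langle D_{G'}F_N,Q\rangle_N=v\,\langle D_GF_N,Q\,(D\Theta_N)^*\rangle_N$$
for every polynomial $Q$. We pass to the limit using (b) for $F_N$ and (c) for $\Theta_N$, and obtain $\J'F=v\,(\J F)\Lambda$. So each component of $F$ satisfies \eqref{eq:pde}. Since $\|F_N\|_N^2=\langle\xi-p(G),F_N\rangle_N$, Proposition \ref{prop:trade} gives
$$\|F\|_2^2=\langle X^\eps-p(S),F\rangle=\langle r-p(S),F\rangle\le\|r-p(S)\|_2\|F\|_2 .\qedhere$$
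\end{proof}

Let $\xi_1,\dots,\xi_k$ be independent copies of $\Theta_N(G')$, and let $Y=k^{-1/2}\sum_l\xi_l$. This vector is $\frac\eps2$-uniformly log-concave. We use the notation of Lemma \ref{lem:flow} for it, and set
$$H_u=I-u^2A_u,\qquad\Delta_u=A_u-H_u=(1+u^2)A_u-I .$$
These operators are evaluated at $Z_u$ unless stated otherwise. If $e^{-V_u}$ is the density of $Z_u$, then $\nabla V_u(z)=\E[G\mid Z_u=z]$ and $D^2V_u=H_u$, with $0\le H_u\le I$. The operator $\Delta_u$ would vanish if $Y$ were a standard Gaussian. The following estimate is the heart of the proof.

\begin{prop}\label{prop:key}
Let $\delta=90R^3/\sqrt k$. For $0<u\le\sqrt k/(3R)$,
$$[\Delta_u]\le\delta\,(1+u)\,[H_{\sqrt2u}] .$$
\end{prop}

\begin{proof}
Put $w=\sqrt2u$ and $v=w/\sqrt k\le1/(2R)$. Write $G=(G_1+G_2)/\sqrt2$ with $G_1,G_2$ independent standard Gaussians. Then $\sqrt2Z_u=G_2+Z'$, where $Z'=G_1+wY$ has the law of $Z_w$.

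Let $p=r^{(1)}+\dots+r^{(d)}$ and $h(z)=\E[Y-\sqrt k\,p(G_2)\mid Z_u=z]$. For each $l$, the vector $Z_u$ is a function of $G_2+v\xi_l$ and of variables independent of $(G_2,\xi_l)$. Lemma \ref{lem:cond} therefore gives
\begin{equation}\label{eq:hsmall}
\limsup_N\|h(Z_u)\|_N\le\sqrt k\,\|r-p(S)\|_2 .
\end{equation}
Write $\sqrt k\,p(g)=wg+q(g)$. By Proposition \ref{prop:r} and the choice of $\eps$,
\begin{equation}\label{eq:q}
\sqrt2\,[Dq(G_2)]=\sqrt2\,\|\J q(S)\|\le\sqrt2\,\frac{30R^3}{\sqrt k}(w+w^2)\le\delta u(1+u).
\end{equation}

By symmetry, $\E[wG_2\mid Z_u]=u\E[G\mid Z_u]$. Given $Z_u=z$, the vector $G_2$ has density proportional to $\exp(-|g|^2/2-V_w(\sqrt2z-g))$. Differentiating in $z$, we obtain
$$Dh=u\Delta_u+\Xi,\qquad\Xi=\sqrt2\,\Cov\big(q(G_2),\nabla V_w(Z')\mid z\big).$$
This conditional density is $1$-uniformly log-concave. For every unit vector $e$, the Cauchy--Schwarz and Poincar\'e inequalities give
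$$|\langle e,\Xi e\rangle|\le\sqrt2\ \E\big[|Dq(G_2)^*e|^2\mid z\big]^{1/2}\ \E\big[|H_w(Z')e|^2\mid z\big]^{1/2}.$$
Let $b=\delta(1+u)[H_w]$. We split $Dq(G_2)$ and $H_w(Z')$ as in the definition of $[\,\cdot\,]$, and use \eqref{eq:q} and $\|H_w\|\le1$. As $e$ runs over an orthonormal eigenbasis of $\Delta_u(z)$, we get
$$|\langle e,\Xi e\rangle|\le ub+\beta_e,\qquad\text{where }\ \E\sum_e\beta_e^2=o(N^2).$$

Let $\chi(t)=\operatorname{sign}(t)(|t|-b)_+$ and $B=\chi(\Delta_u)$. Since $t\chi(t)=\chi(t)^2+b|\chi(t)|$, a computation in this eigenbasis gives
$$\langle Dh,B\rangle_{HS}\ge u\|B\|_{HS}^2-\|B\|_{HS}\Big(\sum_e\beta_e^2\Big)^{1/2}.$$
By \eqref{eq:A}, $B$ is bounded in operator norm and Lipschitz in $z$ for $\|\cdot\|_{HS}$, uniformly in $N$. So $\|B\|_N^2+\|DB\|_N^2\le c^2$, with $c$ independent of $N$ and $d$. We integrate by parts in $G$, conditionally on $Y$. The Gaussian divergence of a vector field $a$ has second moment at most $\E|a|^2+\E\|Da\|_{HS}^2$, and applying this to the rows of $B$ yields
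$$u\|B\|_N^2\le\langle Dh,B\rangle_N+o(1)\le c\,\|h(Z_u)\|_N+o(1).$$
The operator $B$ does not depend on $d$. Letting $N\to\infty$ and then $d\to\infty$ in \eqref{eq:hsmall}, we find that $\|B\|_N\to0$. Since $\|\Delta_u-B\|\le b$, this proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:clt}]
We first choose $u_0>0$ and a continuous function $b$, depending only on $k$, such that $[\Delta_u]\le b(u)$ for $0<u\le u_0$ and
\begin{equation}\label{eq:L}
L:=\frac1{u_0}\exp\int_0^{u_0}\frac{u\,(1+b(u))}{1+u^2}\,du\le1+\frac C{\sqrt k}.
\end{equation}
If $\delta>1/8$, then $k$ is bounded by a universal constant. Since $[H_u]\le1$, we can take $u_0=1/(3R)$ and $b=180R^3$.

Suppose that $\delta\le1/8$, and let $u_*=1/(8\delta)$, so that $1\le u_*\le\sqrt k/(3R)$. We have $H_u=(I-u^2\Delta_u)/(1+u^2)$. For $u\le u_*$, Proposition \ref{prop:key} therefore gives
$$[H_u]\le\frac1{1+u^2}+\frac14[H_{\sqrt2u}].$$
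The bound $[H_u]\le2/(1+u^2)+u^2/u_*^2$ is trivial for $u\ge u_*$, and by the last inequality it passes from $\sqrt2u$ to $u$. It thus holds for all $u>0$. For $u\le u_0:=\sqrt{u_*}$ it implies $[H_{\sqrt2u}]\le6/(1+u^2)$. We can then take $b(u)=6\delta(1+u)/(1+u^2)$. Since $\int_0^\infty u(1+u)(1+u^2)^{-2}du=\frac12+\frac\pi4$, we get $L\le(1+8\delta)^{1/2}e^{8\delta}$, and \eqref{eq:L} follows.

Assume now that $\eps\le1/u_0$. Let $\Phi_u$ be the flow associated with $Y$, and set $T_N=\eps\Phi_{1/\eps}$. The operator $M_u=D\Phi_u(G)$ solves $\partial_uM_u=uA_u(\Phi_u(G))M_u$. Let $\tilde M_u$ solve the same equation, with $\tilde M_0=I$, after the eigenvalues of $A_u$ have been truncated at $a(u)=(1+b(u))/(1+u^2)$ for $u\le u_0$. For $u\ge u_0$ we have $uA_u\le1/u$, so $\eps\|\tilde M_{1/\eps}\|\le L$. Duhamel's formula and dominated convergence give
$$\|M_{1/\eps}-\tilde M_{1/\eps}\|_N\le c(\eps)\int_0^{u_0}\big\|(A_u(Z_u)-a(u))_+\big\|_N\,du\longrightarrow0 .$$
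Hence $[DT_N]\le L$. By Lemma \ref{lem:limit}, a subsequence of $T_N$ converges to a centered $T^\eps\in H^1(S)^n$ with $\|\J T^\eps\|\le L$.

The vector $T_N(G)$ has the law of $Y+\eps G$. By Remark \ref{rmq}, $T^\eps$ has the law of the normalized sum of $k$ free copies of $X^\eps$, plus $\eps$ times a free standard semicircular tuple. Its moments converge to those of $Y^k$ as $\eps\to0$.

The $T^\eps$ are bounded in $H^1(S)^n$, and bounded in norm by \eqref{eq:bounded}. The inclusion $H^1(S)\subset L^2$ is compact, since there are finitely many words of each length. Along a sequence $\eps\to0$, the tuples $T^\eps$ therefore converge in $L^2$ to a bounded tuple $T\in H^1(S)^n$, and $\J T^\eps\to\J T$ weakly. Then $T$ has the law of $Y^k$, and $\|\J T\|\le L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $X$ is not constant, write $X=\varphi(X)+BX'$, where $B$ is a real matrix with $\|B\|=\|\Cov(X)\|^{1/2}$ and $X'$ is an isotropic affine image of $X$ with at most $n$ components. The tuple $X'$ is log-concave, and we apply Theorem \ref{thm:clt} to it with $k=1$.
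\end{proof}

It remains to derive the functional inequalities.

\begin{proof}[Proof of Corollary \ref{cor}]
We may take $X=T$. By \eqref{eq:chain}, $f=P(T)$ belongs to $H^1(S)$ and $\|\partial f\|_2\le L\|\partial P(X)\|_2$. Item 1 follows from Biane's logarithmic Sobolev inequality \cite{Bia97}, which is the same inequality on $H^1(S)$ with right-hand side $2\|\partial f\|_2^2$. Item 3 follows from the min-max principle for the number operator $\mathcal N=\partial^*\partial$, as in \cite{Mil18}.

For item 2 we need the bound $\|f-\varphi(f)\|_3\le C'\|\partial f\|_2$ on $H^1(S)$. Bo\.zejko's inequality \cite{Boz99} states that $\|g\|\le(d+1)\|g\|_2$ for $g$ in the span of the $W_I$ with $|I|=d$. The part $f_j$ of $f$ with degrees in $[2^j,2^{j+1})$ thus satisfies $\|f_j\|\le2\cdot2^{3j/2}\|f_j\|_2$. Real interpolation bounds the norm of $f-\varphi(f)$ in $(L^2,L^\infty)_{1/3,2}\subset L^3$ by a universal multiple of $(\sum_j2^j\|f_j\|_2^2)^{1/2}\le\|\partial f\|_2$.

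For item 4 we follow the Gaussian construction of \cite{Cha09}. For $P\in\mathcal P^n$,
$$\langle T,P(T)\rangle=\big\langle\J\mathcal N^{-1}T,\ (\J P)(T)\,\J T\big\rangle .$$
The conditional expectation of $(\J\mathcal N^{-1}T)(\J T)^*$ onto $M_n(W^*(T)\bar\otimes W^*(T)^{op})$ is therefore a free Stein kernel. The maps $e^{-t\mathcal N}$ are unital and completely positive, and
$$\J\mathcal N^{-1}T=\int_0^\infty e^{-t}\,(e^{-t\mathcal N}\otimes e^{-t\mathcal N})(\J T)\,dt .$$
So this kernel has norm at most $L^2$.
\end{proof}

\end{document}
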